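# Mesoscopic eigenvalue fluctuations for lattice Anderson Hamiltonians: the Altshuler–Shklovskii law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson Hamiltonian with an independent Gaussian potential of strength $\lambda$ on a discrete torus of side $L$ in dimension $d=2,3$. The coupling may tend to zero as an arbitrarily small power of $1/L$. We prove a central limit theorem for linear statistics of the bulk eigenvalues on every energy scale from just above the level spacing up to a fixed power of $\lambda$. The variance is expressed by the heat trace of an effective diffusion. Below the Thouless energy it reduces to the Dyson–Mehta variance of the Gaussian Orthogonal Ensemble. Above it, the eigenvalue counting function converges to a fractional Brownian motion of Hurst index $d/4$. This confirms, at weak disorder, a prediction made by Altshuler and Shklovskii in 1986.

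## 1. Introduction

### 1.1 The model and main results

An electron in a disordered metal scatters many times before it crosses the sample, so its large-scale motion is a diffusion. Physicists have long held that this diffusion can be read off from the fluctuations of the energy levels. The relevant scale is the Thouless energy, the inverse of the time needed to diffuse across the sample. In narrower energy windows the levels should fluctuate like those of a random matrix. For wider windows, Altshuler and Shklovskii [1] predicted that the variance of the number of levels grows as the width to the power $d/2$.

Biskup, Fukushima and König [5] proved a central limit theorem (CLT) for the lowest eigenvalues of lattice Anderson Hamiltonians. Their disorder is so weak that the eigenfunctions stay close to those of a deterministic operator. In the present article we prove a CLT in the diffusive regime, where there is no such approximation.

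Let $d\in\{2,3\}$ and $N:=L^d$. On functions on the torus $(\mathbb Z/L\mathbb Z)^d$ consider
$$H:=H_0+\lambda\xi,\qquad (H_0f)(x):=-\sum_{w\colon|w-x|=1}f(w),$$
where the $\xi(x)$ are independent standard normals. The symbol of $H_0$ is $\omega(p)=-2\sum_j\cos p_j$. We study the eigenvalues $E_1\le\dots\le E_N$ of $H$ at distance of order $\eta$ from an energy $E$. All limits are taken as $L\to\infty$, and $\lambda,\eta,E$ may depend on $L$ subject to:

**Assumption 1.1.** There are $\delta>0$ and a compact set $I\subset(-2d,2d)\smallsetminus\{-2,0,2\}$ such that
$$E\in I,\qquad 0<\lambda\le L^{-\delta},\qquad N^{-1+\delta}\le\eta\le\lambda^{20}.$$

For $p$ uniform on $[-\pi,\pi]^d$, let $\rho(E)$ be the density of $\omega(p)$ at $E$, and let $\mathsf v^2$ be the conditional mean of $(\partial_1\omega)^2$ given $\omega=E$. The diffusion constant, the Thouless energy and the heat trace of the unit torus are
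$$\mathsf D:=\frac{\mathsf v^2}{2\pi\rho(E)\lambda^2},\qquad E_{\rm Th}:=\frac{\mathsf D}{L^2},\qquad \vartheta(s):=\sum_{n\in\mathbb Z^d}e^{-4\pi^2|n|^2s}.$$
Write $\mathcal N(f):=\sum_if\bigl((E_i-E)/\eta\bigr)$ and $\hat f(s):=\int f(x)e^{isx}\,dx$. Our main result is:

**Theorem 1.2.** *Suppose Assumption 1.1 holds, let $f\in C_c^\infty(\mathbb R)$ be real and non-zero, and set*
$$\sigma_f^2:=\frac1{\pi^2}\int_0^\infty|\hat f(s)|^2\,s\,\vartheta\Bigl(\frac{E_{\rm Th}}\eta s\Bigr)\,ds.\tag{1.1}$$
*Then $\operatorname{Var}\mathcal N(f)/\sigma_f^2\to1$, and $(\mathcal N(f)-\mathbb E\mathcal N(f))/\sigma_f$ tends in law to a standard normal.*

If $\lambda=L^{-\alpha}$ with $0<\alpha<1/11$, the admissible scales extend by a power of $L$ to both sides of $E_{\rm Th}$. For $\eta\ll E_{\rm Th}$ only $n=0$ contributes, and (1.1) is the mesoscopic variance of the Gaussian Orthogonal Ensemble (GOE). For $\eta\asymp E_{\rm Th}$ it describes the crossover. Above $E_{\rm Th}$ we can also treat sharp windows:

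**Theorem 1.3.** *Suppose Assumption 1.1 holds and $\eta\ge N^\delta E_{\rm Th}$. Let $\mathsf n(x)$ be the number of eigenvalues in $(E,E+\eta x]$. Then the finite-dimensional distributions and the covariances of*
$$(E_{\rm Th}/\eta)^{d/4}\bigl(\mathsf n(x)-\mathbb E\mathsf n(x)\bigr),\qquad x\ge0,$$
*converge to those of the centered Gaussian process $W$ with $W_0=0$ and*
$$\mathbb E(W_x-W_{x'})^2=C_d|x-x'|^{d/2},\qquad C_2=\frac1{4\pi^2},\quad C_3=\frac{\sqrt2}{6\pi^3}.$$

**Remark 1.4.** The side $L$ may be an arbitrarily large power of the mean free path $\lambda^{-2}$, but we do not reach fixed $\lambda$. The proof uses that the potential is Gaussian. The exponent $20$ is an artifact, and any exponent above $2$ should do. In $d\ge4$ the integral (1.1) diverges at $s=0$ for general $f$.

### 1.2 Key underlying idea

Put $T:=\lambda^2$ and realize $\lambda\xi(x)$ as $B_x(T)$, for independent Brownian motions $B_x$. Define
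$$\mathfrak s^2:=\frac{1+(\eta/E_{\rm Th})^{d/2}}{\eta^2},\qquad \mathcal C(z,z'):=\sum_{n\in\mathbb Z^d}\frac2{\bigl(4\pi^2|n|^2E_{\rm Th}-i(z-\bar z')\bigr)^2}.$$
Both results follow from an approximation of the trace of the resolvent by a martingale with nearly deterministic brackets.

**Theorem 1.5.** *Suppose Assumption 1.1 holds and fix $R>1$. There are continuous complex martingales $Y(z)$, started at zero, such that*
$$\mathbb E\bigl|\operatorname{Tr}(H-z)^{-1}-\mathbb E\operatorname{Tr}(H-z)^{-1}-Y_T(z)\bigr|^2=o(\mathfrak s^2),\tag{1.2}$$
$$\mathbb E\bigl|\langle Y(z),\overline{Y(z')}\rangle_T-\mathcal C(z,z')\bigr|+\mathbb E\bigl|\langle Y(z),Y(z')\rangle_T\bigr|=o(\mathfrak s^2),\tag{1.3}$$
*uniformly for $z,z'$ in $\{|z-E|\le R\eta,\ \operatorname{Im}z\ge\eta/R\}$.*

At time $t$ we replace the part of the potential that is still to come by a complex potential $(T-t)m_t$. The resulting resolvent $G_t$ is close to a martingale. A constant $m_t$ would leave too large a drift, because $G_t(x,x)$ retains fluctuations of order $\lambda$ created at early times. We therefore let $m_t(x)$ be a *moving average* of $G_t(x,x)$. The lag $u_t(x)=G_t(x,x)-m_t(x)$ then feels only the current scale.

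After an explicit correction, the log-determinant has drift proportional to $\sum_xu_t(x)^2$. Two effects make the fluctuations of this sum negligible. The complex numbers $u_t(x)^2$ cancel within a box of the current diffusive length, and distant boxes are nearly independent.

The brackets in (1.3) are governed by $\sum_{x,w}|G_t(x,w)|^4$. We show that this is asymptotically *twice* the squared Hilbert–Schmidt norm of the diffusion propagator. That is the source of the factor $2$ in $\mathcal C$.

### 1.3 Outline

Section 2 reviews earlier work. Section 3 constructs the flow and compares it with a diffusion. Section 4 proves that the resolvent is local on the diffusive scale and deduces concentration of the drift. The three theorems are proved in Section 5.

## 2. Related work

### 2.1 Low-lying eigenvalues

In our normalization, the setting of [5] has $\lambda=L^{-2}$ and Dirichlet boundary conditions. Its CLT was extended to unbounded potentials in [6]. Bal [3] had earlier treated a continuum model in $d\le3$, and the crushed-ice problem is the subject of [4]. As in [5], our CLT comes from a martingale. Its bracket, however, involves no limiting eigenfunction.

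### 2.2 Level statistics

Formula (1.1) is the prediction of [1], in the time-domain form due to Argaman, Imry and Smilansky [2]. Its random-matrix limit goes back to Dyson and Mehta [9]; see He and Knowles [12] for Wigner matrices.

The closest rigorous results are those of Erdős and Knowles [10]. They proved the Altshuler–Shklovskii formulas for random band matrices of width $W$, on scales $\eta\gg W^{-d/3}$, by a diagrammatic expansion. We know of no earlier proof for a random Schrödinger operator. On the microscopic scale, Poisson statistics hold in the localized regime [15], and Valkó and Virág [20] obtained GOE statistics on long thin boxes with vanishing disorder.

### 2.3 Delocalization and quantum diffusion

Quantum diffusion slightly beyond the time $\lambda^{-2}$ was proved by Erdős, Salmhofer and Yau [11] and by Black, Drogin and Hernández [7]. The latter work controls fluctuations by fourth moments of resolvent rows.

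The preprint [16] establishes absolutely continuous spectrum at fixed weak disorder in $d\ge3$. It uses a site-dependent self-energy and propagates three quantities: the entrywise square of the resolvent, its row fourth moments, and the inverse of the Laplacian given by the Ward identity. Proposition 3.3 propagates the same three quantities in continuous time, and we claim no novelty for that scheme. We give a full proof because we need $d=2$, sharp dependence on the scale, and the exact diffusion constant. Related energy estimates for band matrices appear in [14].

Resolvent flows along characteristics are standard for random matrices [17, 8], and they are used for mesoscopic CLTs in [13]. Our correction to the log-determinant is analogous to the reaction term of Thouless, Anderson and Palmer [18].

## 3. Convergence to the diffusion model

### 3.1 Notations

Constants $c,C$ may depend on $\delta$, $I$ and other fixed parameters, and $L$ is always large. A quantity is *negligible* if it is $O(N^{-b})$ for every $b$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $X\prec X'$, or $X=O_\prec(X')$, if for every $\epsilon>0$ we have $|X|\le N^\epsilon X'$ w.o.p.

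Inside matrix products, functions on the torus are regarded as diagonal matrices. We use $\circ$ for the entrywise product, a bar for the entrywise conjugate, and $f\cdot g:=\sum_xf_xg_x$. The operator, Hilbert–Schmidt and Schatten norms are $\|\cdot\|$, $\|\cdot\|_{\rm HS}$ and $\|\cdot\|_{S_p}$. The graph distance is $|x-w|$. Momenta $k$ range over $(2\pi/L)\mathbb Z^d\cap(-\pi,\pi]^d$, and $dp$ is the normalized measure on $[-\pi,\pi]^d$.

For $t\in[0,T]$ set
$$h_t:=T-t+\eta,\qquad \ell_t:=(\lambda^2h_t)^{-1/2},\qquad \mathcal M_t:=1+(h_t/E_{\rm Th})^{d/2}\asymp1+(L/\ell_t)^d.$$
We often omit the index $t$. Assumption 1.1 gives $L\ge\lambda^{-6}$ and
$$\int_0^T\frac{dt}{h_t}\le C\log N,\qquad \mathcal M_t\le\mathcal M_T\Bigl(\frac{h_t}\eta\Bigr)^{3/2},\qquad \mathfrak s^2=\frac{\mathcal M_T}{\eta^2}\ge cN\lambda^{-7}.\tag{3.1}$$

We will use a continuous-time form of the matrix martingale inequality of [19].

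**Lemma 3.1.** *Let $X_t=\sum_w\int_0^tX^w\,dB_w$ be a matrix of size at most $N$. Let $b_t\in[N^{-C},N^C]$ be deterministic and non-decreasing. Suppose that for all $t$,*
$$\int_0^t\max\Bigl\{\Bigl\|\sum_wX^wX^{w*}\Bigr\|,\Bigl\|\sum_wX^{w*}X^w\Bigr\|\Bigr\}ds\le b_t^2.$$
*Then, w.o.p., $\|X_t\|\le b_t\log N$ for all $t$.*

*Proof.* By Hermitian dilation we may assume $X=X^*$. By Itô's formula and the Golden–Thompson inequality,
$$\operatorname{Tr}e^{\beta X_t}\exp\Bigl\{-\frac{\beta^2}2\int_0^t\Bigl\|\sum_w(X^w)^2\Bigr\|ds\Bigr\}$$
is a supermartingale for real $\beta$. Apply the maximal inequality on each of the $O(\log N)$ intervals where $b_t$ varies by at most a factor of two. $\square$

When the hypothesis holds only w.o.p., we apply the lemma to the integral stopped at its first failure.

### 3.2 The free resolvent

Let $\mathfrak m:=\int(\omega-E-i0)^{-1}dp$ and $\mu:=\operatorname{Im}\mathfrak m=\pi\rho(E)$.

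**Lemma 3.2.** *There is $c_0\in(0,1)$ with the following property. Let $\zeta,\zeta'=E+O(\lambda^2)$ have imaginary parts at least $c\lambda^2$, and let $M,M'$ be the resolvents of $H_0$ at these points. Then:*

1. *$|M_{xx}-\mathfrak m|\le C\lambda^2$ and $|M_{xw}|\le C\lambda^{-2}e^{-c\lambda^2|x-w|}$.*
2. *$\|M\circ M'\|\le\lambda^{c_0-2}$ and $\sum_w|M_{xw}|^4\le\lambda^{c_0-2}$.*
3. *With $y:=\operatorname{Im}\zeta$, the function $\mathcal L_0(k):=y\sum_x|M_{0x}|^2(1-\cos k\cdot x)$ is comparable to $\min\{1,|k|^2\lambda^{-4}\}$. For $|k|\le\lambda^{9/4}$,*
$$\mathcal L_0(k)=\frac{\mu\mathsf v^2|k|^2}{4y^2}\bigl(1+O(\lambda^{1/4})\bigr).$$

*Proof.* The exponential bound is the Combes–Thomas estimate. Since $L\ge\lambda^{-6}$, it allows us to compute on $\mathbb Z^d$ with negligible errors. The set $I$ contains no critical value of $\omega$, so $\rho$ and $\mathsf v$ are smooth near $I$. This gives (1).

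For (2), the symbol of $M\circ M'$ is
$$\int\frac{dp}{(\omega(p)-\zeta)(\omega(p+k)-\zeta')}=\int_0^1ds\int\frac{dp}{(\omega_s(p)-\zeta_s)^2}.$$
Here $\zeta_s=s\zeta+(1-s)\zeta'$ and, after a shift of $p$, $\omega_s=-2\sum_ja_j\cos p_j$ with
$$a_j^2=1-4s(1-s)\sin^2(k_j/2)\ge(1-2s)^2.$$
Let $\beta$ be a small power of $\lambda$. Call $s$ *bad* if one of the numbers $2\sum_j\pm a_j$ is within $\beta$ of $E$. The product of $E-2\sum_j\pm a_j$ over all signs is a polynomial in $s$ of degree at most $8$, with modulus at least $c$ at $s=0$. By the Remez inequality, the bad set has measure at most $C\beta^{1/8}$.

For good $s$ we have $|\nabla\omega_s|\ge c\beta$ wherever $|\omega_s-E|\le\beta/2$. Three integrations by parts then bound the inner integral by $C\beta^{-C}$. For bad $s$ we have $\max_ja_j\ge c$, because $|E|\ge c$. In terms of the Bessel function $\mathsf J_0$, the inner integral is then at most
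$$\int_0^\infty te^{-c\lambda^2t}\prod_j|\mathsf J_0(2a_jt)|\,dt\le C\lambda^{-2}|1-2s|^{-1/2}.$$
Hence the symbol is at most $C\beta^{-C}+C\beta^{1/16}\lambda^{-2}$, which proves the first bound. For $M'=M$ the symbol has $L^1$-norm at most $(\int|\omega-\zeta|^{-1}dp)^2\le C\log^2\lambda$. Plancherel's theorem gives the second bound, after decreasing $c_0$.

For (3), put $\gamma(p):=\omega(p+k)-\omega(p)$. Then
$$\mathcal L_0(k)=\frac y2\int\frac{\gamma^2\,dp}{|\omega-\zeta|^2\,|\omega+\gamma-\zeta|^2}.$$
Expanding for $|k|\le c\lambda^2$ and using $\int(x^2+y^2)^{-2}dx=\pi/(2y^3)$ gives the asymptotic formula. Together with $\mathcal L_0\le2\operatorname{Im}M_{00}$, it also gives the upper bound.

For the lower bound, suppose $\gamma$ vanishes on $\{\omega=E\}$. The reflections $p_j\mapsto-p_j$ force $k\in\{0,\pi\}^d$. Then $\gamma=4\sum_{j\colon k_j=\pi}\cos p_j$, and $E\ne0$ forces $k=0$. Likewise, no directional derivative of $\omega$ vanishes identically on $\{\omega=E\}$. By compactness, for every $k$ there is a ball of radius $c$, centered on $\{\omega=E\}$, on which $|\gamma|\ge c|k|$. Integrate over the part of this ball where $|\omega-E|\le\lambda^2$. $\square$

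### 3.3 The flow

For $R\ge\max\{2,1/\mu\}$ define
$$\mathcal U_t^R:=\bigl\{z\colon|z-E|\le Rh_t,\ y_t\ge h_t/R\bigr\},\qquad y_t:=\operatorname{Im}z+\mu(T-t).$$
These convex sets shrink as $t$ grows, and $y_t\asymp h_t$ on them. The disc of radius $h_t/(2R)$ around a point of $\mathcal U_t^R$ lies in $\mathcal U_t^{2R}$. Thus, by Cauchy's formula, a $z$-derivative costs a factor $C/h_t$.

Define a function $m_t$ on the torus by $m_0=\mathfrak m$ and
$$\dot m_t=\frac{u_t}{h_t},\qquad u_t(x):=G_t(x,x)-m_t(x),\tag{3.2}$$
where
$$G_t:=(H_0+B(t)-Z_t)^{-1},\qquad Z_t:=z+(T-t)m_t.$$
The solution exists, and is holomorphic in $z$, as long as $\operatorname{Im}Z_t>0$. The matrix $G_t$ is symmetric and $G_T=(H-z)^{-1}$. Put
$$K:=G\circ G,\qquad A:=G\circ\bar G,\qquad P:=yA,\qquad \kappa:=1+(T-t)/h\in[1,2].$$
Itô's formula gives
$$dG=-G\,dB\,G+\kappa\,GuG\,dt,\tag{3.3}$$
and, as an identity between vectors,
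$$d(u/h)=h^{-1}\bigl(-K\,dB+\kappa Ku\,dt\bigr).\tag{3.4}$$
Let $G^\#$ stand for either $G(z')$ or $\overline{G(z)}$, and set $J:=G\circ G^\#$. This includes $J=K$ and $J=A$. Then
$$dJ=J^2dt+G^\#\circ dG+G\circ dG^\#.\tag{3.5}$$

Let $\mathcal L$ be the Laplacian with conductances $P_{xw}$. For real $f$,
$$\mathcal E(f):=\langle f,\mathcal Lf\rangle=\tfrac12\sum_{x,w}P_{xw}(f_x-f_w)^2=\tfrac y2\bigl\|[f,G]\bigr\|_{\rm HS}^2.$$
Let $\Gamma$ be its inverse on functions of mean zero. We compare $\Gamma$ with the Fourier multiplier
$$\Gamma^\star_t(k):=\frac1\mu+\frac{y_t}{y_0}\Bigl(\frac1{\mathcal L_0(k)}-\frac1\mu\Bigr),\qquad k\ne0,$$
where $\mathcal L_0$ is taken at $\zeta=z+T\mathfrak m$. Set $P^\star:=\mu-1/\Gamma^\star$ and $P^\star(0):=\mu$. Lemma 3.2(3) yields
$$\Gamma^\star(k)\asymp1+(\ell|k|)^{-2},\qquad |P^\star(k)|\le C\min\bigl\{1,\ h\lambda^{-2}+(\ell|k|)^{-2}\bigr\}.\tag{3.6}$$

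### 3.4 Regularity bounds

Our control parameters are
$$q_t:=\lambda^{c_0-2}+\frac{\mathcal M_t}{Nh_t^2},\qquad \psi_t:=(h_tq_t)^{1/2},\qquad \Psi:=\Bigl(\lambda^{c_0}+\frac1{N\eta}\Bigr)^{1/10}.$$
Both $q_t$ and $\psi_t/h_t$ increase with $t$. Moreover, $\psi_t\le C\Psi^5$ and $\lambda^{1/10}\le\Psi\le N^{-c}$.

**Proposition 3.3.** *Fix $R$ and a sufficiently small $\epsilon>0$. W.o.p., for all $t\le T$ and $z,z'\in\mathcal U_t^R$, the flow exists up to time $t$ and*

* *(a) $\|u\|_\infty\le N^{3\epsilon}\psi$,*
* *(b) $\|G(z)\circ G(z')\|\le\Psi/h$,*
* *(c) $(1-\Psi)\Gamma^\star\le\Gamma\le(1+\Psi)\Gamma^\star$,*
* *(d) $Q:=\max_x\sum_w|G_{xw}|^4\le N^\epsilon q$.*

*Moreover, for both choices of $J$ and all $x$,*
$$(J_t^2)_{xx}=(J_0^2)_{xx}+4\int_0^t(J_s^3)_{xx}\,ds+O(N^{2\epsilon}\Psi q_t).\tag{3.7}$$

*Proof.* Take $\epsilon$ such that $N^{100\epsilon}\Psi\le1$, and fix $z,z'$. Stop when one of them leaves $\mathcal U_t^R$, or when one of (a–d) fails for either point or for any pair formed from them. By Lemma 3.2, the bounds hold initially with room to spare. By continuity it suffices to show that, w.o.p., they hold up to the stopping time with the errors halved.

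*Step 1: Consequences of the bounds.* Integrating (3.2) gives $\|m-\mathfrak m\|_\infty+\|u\|_\infty\le\Psi^3$. Hence $\operatorname{Im}Z=y(1+O(\Psi^3))$. The Ward identity $\operatorname{Im}G=G(\operatorname{Im}Z)G^*$ now gives
$$\sum_wP_{xw}=\mu+O(\Psi^3),\qquad \|G\|\le C/h,\qquad \|G\|_{2\to\infty}\le Ch^{-1/2}.\tag{3.8}$$
By interpolation and duality, $\|G\|_{2\to4}=\|G\|_{4/3\to2}\le Ch^{-3/4}$. Applying the Cauchy–Schwarz inequality row by row, we get for every matrix $X$
$$\sum_{x,w}A_{xw}|(XG)_{xw}|^2\le CQ^{1/2}h^{-3/2}\|X\|_{\rm HS}^2\le\Psi^4h^{-2}\|X\|_{\rm HS}^2.\tag{3.9}$$
Finally, (c) and (3.8) imply
$$\|P-P^\star\|\le C\Psi.\tag{3.10}$$

*Step 2: Bound (a).* Each coordinate of $\int h^{-1}K\,dB$ has bracket at most $N^\epsilon(\psi_t/h_t)^2$. Let $p:=1/\epsilon$. Since $\|K\|_{\infty\to\infty}\le C/h$, bound (b) and the Riesz–Thorin theorem give $\|K\|_{p\to p}\le C\Psi^{2/p}/h$. The time integral of this tends to zero. As $|u_0|/h_0\le C$, equation (3.4) and Lemma 3.1 yield
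$$\sup_{s\le t}\|u_s/h_s\|_p\le CN^{2\epsilon}\psi_t/h_t.$$

*Step 3: Bound (b).* Write $G'=G(z')$ and use (3.5). The row and column sums of the absolute values of $G'\circ(GuG)$ are at most $C\|u\|_\infty h^{-2}$. Also $\|J^2\|\le\Psi^2h^{-2}$.

The coefficient of $-dB_w$ in $G'\circ dG$ is a symmetric matrix. It maps $f$ to the vector with entries $G_{xw}(G'fG)_{xw}$. By (3.9), the squared norms of these vectors sum over $w$ to at most $C\Psi^4h^{-3}\|f\|_2^2$. The term $G\circ dG'$ is handled in the same way. Lemma 3.1 gives
$$h\|J\|\le2\lambda^{c_0}+C\Psi^2\log N\le\Psi/2.$$

*Step 4: Bound (c).* Abbreviate $C_f:=[f,G]$. Since $f$ commutes with $u$,
$$[f,GuG]=C_fuG+GuC_f.$$
So the terms containing $u$ contribute $O(\Psi^3/h)\mathcal E(f)$ to the drift of $\mathcal E(f)$. The term $A^2$ in (3.5) contributes $y^{-1}$ times
$$\tfrac12\sum_{x,v,w}P_{xv}P_{vw}(f_x-f_w)^2=\sum_v\Bigl(\sum_wP_{vw}\Bigr)\sum_xP_{xv}(f_x-f_v)^2-\|\mathcal Lf\|_2^2.$$
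Using (3.8) and $\dot y=-\mu$ we obtain, in the sense of quadratic forms,
$$d\mathcal L=y^{-1}\bigl(\mu\mathcal L-\mathcal L^2+O(\Psi^3)\mathcal L\bigr)dt+\sum_w\mathcal L^wdB_w,$$
where
$$(\mathcal L^wf)_x=-2y\operatorname{Re}\bigl[G_{xw}(\overline{C_f}G)_{xw}\bigr].$$
Each $\mathcal L^w$ is symmetric and annihilates constants. By (3.9) and (3.8), respectively,
$$\sum_w\|\mathcal L^wf\|_2^2\le C\Psi^4\mathcal E(f)/h,\qquad \sum_w\|\mathcal L^wf\|_1^2\le C\mathcal E(f)/h^2.$$
By (c) and (3.6), every $\nu$ of mean zero satisfies
$$\langle\nu,\Gamma\nu\rangle\le C\|\nu\|_2^2+Ch\lambda^2\log N\,\|\nu\|_1^2.$$
Consequently,
$$\sum_w\mathcal L^w\Gamma\mathcal L^w\le C\Psi^4\mathcal L/h.\tag{3.11}$$
Since $\Xi:=\Gamma^\star/y$ satisfies $\dot\Xi=y^{-2}$, Itô's formula for the inverse gives
$$d(\Gamma/y-\Xi)=O(\Psi^3/h)\,\Xi\,dt-y^{-1}\sum_w\Gamma\mathcal L^w\Gamma\,dB_w.$$
As $\Xi$ is increasing, the drift integrates to $O(\Psi^3\log N)\,\Xi_t$.

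For the martingale, fix $t_1$ and put $X^w:=y^{-1}\Xi_{t_1}^{-1/2}\Gamma\mathcal L^w\Gamma\,\Xi_{t_1}^{-1/2}$. Before time $t_1$ we have $\Gamma\le2y\,\Xi_{t_1}$, so (3.11) gives $\sum_w(X^w)^2\le C\Psi^4/h$. By Lemma 3.1, the martingale lies between $\pm C\Psi^2\log^2N\,\Xi_{t_1}$ up to time $t_1$. Now $\Xi$ changes by a bounded factor when $y$ is halved. Thus $O(\log N)$ choices of $t_1$ give the improved form of (c).

*Step 5: Formula (3.7).* Set $K^\#:=G^\#\circ G^\#$. The second-order Itô terms of $(J^2)_{xx}=\sum_v(G_{xv}G^\#_{xv})^2$ add up to
$$\bigl(4J^3+K^\#K^2+K(K^\#)^2\bigr)_{xx}.$$
With $\bar Q:=N^\epsilon q$, the last two terms are at most $\Psi\bar Q/h$ each, by (b) and (d).

The first-order terms are $2\sum_v\nu_v\,dG_{xv}$, with $\nu_v:=G_{xv}(G^\#_{xv})^2$, and the same expression with $G$ and $G^\#$ exchanged. Note that $\|\nu\|_{4/3}\le\bar Q^{3/4}$. The drift is therefore at most
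$$C\bar Q^{3/4}\|G\|_{2\to4}\|u\|_\infty h^{-1/2}\le CN^{4\epsilon}\psi^{1/2}q/h.$$
Also $\|G\nu\|_\infty\le\bar Q$ and $\|G\nu\|_2\le Ch^{-3/4}\bar Q^{3/4}$. Hence the bracket grows at a rate of at most
$$C\sum_wA_{xw}|(G\nu)_w|^2\le C\bar Q^{1/2}\|G\nu\|_\infty\|G\nu\|_2\le CN^{3\epsilon}\psi^{1/2}q^2/h.$$
Since $\psi\le C\Psi^5$, Lemma 3.1 proves (3.7).

*Step 6: Bound (d).* Let $\nu$ be the $x$-th row of $A$. Then $\|\nu\|_2^2=(A^2)_{xx}$, $\|\nu\|_1\le C/h$ and $(A^3)_{xx}=\langle\nu,P\nu\rangle/y$. At most $CN^{3\epsilon/4}\mathcal M$ momenta satisfy $\ell|k|\le N^{\epsilon/4}$. On these we use $|\hat\nu|\le\|\nu\|_1$. Together with (3.6) and (3.10), this gives
$$(A^3)_{xx}\le C\bigl(\lambda^{-2}+N^{-\epsilon/2}/h\bigr)(A^2)_{xx}+CN^{3\epsilon/4}q/h.$$
By (3.7) and Gronwall's lemma, $Q\le CN^{3\epsilon/4}q\log N$.

*Step 7: Uniformity.* While (3.8) holds, the right side of (3.2) is Lipschitz in the supremum norm, with constant $C/h$ in $m$ and $C/h^2$ in $z$. So solutions with very close spectral parameters exist for equally long, and all quantities in the statement are $N^C$-Lipschitz in $z,z'$. Apply the improved bounds, with $2R$ in place of $R$, on a polynomially fine net. $\square$

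The net argument of Step 7 applies to the later estimates as well, and we will not repeat it.

### 3.5 The diffusion propagator

Define the Fourier multiplier
$$\Theta_t(z,z'):=\frac{2\mu}{\mathsf D|k|^2-i(z-\bar z')+2\mu(T-t)}.$$
It satisfies $\dot\Theta=\Theta^2$. Because $d\le3$, we have $\|\Theta\|_{\rm HS}^2\le C\mathcal M/h^2\le CNq$ for $z,z'\in\mathcal U_t^R$.

**Corollary 3.4.** *Simultaneously for $t\le T$, $z,z'\in\mathcal U_t^R$ and all $x$,*
$$\bigl(K(z)K(z')\bigr)_{xx}\prec\lambda^{-2}+\Psi q,\tag{3.12}$$
$$\operatorname{Tr}\bigl(K(z)\overline{K(z)}\bigr)-2\operatorname{Tr}\Theta(z,z)^2\prec N(\lambda^{-2}+\Psi q).\tag{3.13}$$

*Proof.* For $J=G(z)\circ G(z')$, the left side of (3.12) is $(J^2)_{xx}$, and $(J^3)_{xx}\prec\Psi q/h$ by (b) and (d). So (3.12) follows from (3.7).

If $h_t\ge\lambda^3$, then $q_t\le C\lambda^{-2}$ and (3.13) is immediate from (d). Suppose now that $h\le\lambda^3$, so that $y_0=\mu\lambda^2(1+O(\lambda))$. For $k\ne0$, both $P^\star$ and $y\Theta(z,z)$ have the form $\mu\beta/(1+\beta)$, with
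$$\beta=\frac y{y_0}\Bigl(\frac\mu{\mathcal L_0(k)}-1\Bigr)\qquad\text{and}\qquad\beta=\frac{2y}{\mathsf D|k|^2},$$
respectively. By Lemma 3.2(3), these two values have ratio $1+O(\lambda^{1/4})$ if $|k|\le\lambda^{9/4}$, and both are $O(\lambda^{1/2})$ otherwise. At $k=0$ both multipliers equal $\mu$.

Thus (3.10) gives $\|A-\Theta\|\le C\Psi/h$, and
$$|\operatorname{Tr}A^3-\operatorname{Tr}\Theta^3|\le\|A-\Theta\|\bigl(\|A\|_{\rm HS}+\|\Theta\|_{\rm HS}\bigr)^2\prec\Psi Nq/h.$$
Note that $\operatorname{Tr}K\bar K=\operatorname{Tr}A^2$, and that $4\operatorname{Tr}\Theta^3$ is the time derivative of $2\operatorname{Tr}\Theta^2$. Now use (3.7), starting from the time at which $h=\lambda^3$. $\square$

From now on, $\tau$ is the first time one of (a–d) fails for the parameter $4R$ and one fixed small $\epsilon$. We put $\tau:=\infty$ if there is no failure, which is the case w.o.p. Before $\tau$, all quantities below are bounded by powers of $N$. Events of negligible probability can therefore be ignored in expectations.

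## 4. Concentration estimate

### 4.1 Locality on the diffusive scale

The Combes–Thomas estimate localizes $G_t$ only on the ballistic scale $1/h_t$. We need the much shorter scale $\ell_t$. We first show that most of the mass of every row of $P$ lies there.

**Lemma 4.1.** *For each sufficiently small $a>0$, w.o.p., for all $t$, $x$ and $z\in\mathcal U_t^{2R}$,*
$$\sum_{w\colon|w-x|\ge N^{2a}\ell_t}P_{xw}\le N^{-a/4}.$$

*Proof.* Take $a$ with $N^{4a}\Psi\le1$. Divide time into $O(1/a)$ stages, where the $j$-th is given by $N^{(j-1)a}\le\ell_t/\ell_0\le N^{ja}$. Let $r_j:=N^{(j+1)a}\ell_0$. Let $\beta_j$ be the largest mass that a row of $P$ puts at distance at least $r_j$ during stage $j$. The value $\beta_0$ refers to $t=0$ and is negligible by Lemma 3.2(1). We may assume that $r_j$ does not exceed the diameter of the torus.

Fix $x$. Let $\chi$ be a smooth bump of radius $r_j/10$, with $0\le\chi\le1$ and $\chi_x=1$. Put $e:=(\mu-P)\chi$. By (3.8),
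$$e_w=\sum_vP_{wv}(\chi_w-\chi_v)+O(\Psi^3).$$
So $e_x+O(\Psi^3)$ dominates the mass to be estimated. At the start of the stage, $\|e\|_\infty\le\beta_{j-1}+CN^{-a}$.

By (3.5), $de=y^{-1}Pe\,dt$ plus two error terms. In each coordinate these are a drift of size $C\|u\|_\infty/h$ and, by (3.9), a martingale whose bracket grows at a rate of at most $C\Psi^4/h$. W.o.p., their total contribution is at most $\Psi$.

Let $\mathsf S$ be a smooth Fourier cutoff to $\ell_t|k|\le2N^{a/10}$, equal to one for $\ell_t|k|\le N^{a/10}$. Its kernel has bounded $\ell^1$-norm. By (3.6), (3.10) and the Riesz–Thorin theorem, for $p\ge2$,
$$\|P(1-\mathsf S)\|_{p\to p}\le C\bigl(h\lambda^{-2}+N^{-a/5}\bigr)^{2/p}.$$
The integral of the right side against $dt/y$ is bounded.

Next put $r:=r_j/\ell_t\in[N^a,N^{2a}]$. By (3.6) and (3.10), $\|e\|_2\le C(r^{-2}+\Psi)r_j^{d/2}$. The kernel of $\mathsf S$ has $\ell^2$-norm at most $C(N^{a/10}/\ell_t)^{d/2}$. Since $d\le3$,
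$$\|\mathsf Se\|_\infty\le CN^{3a/20}r^{d/2}(r^{-2}+\Psi)\le N^{-a/3}.$$
Gronwall's lemma in $\ell^p$ now gives
$$\beta_j\le C_pN^{1/p}\bigl(\beta_{j-1}+N^{-a/3}\log N\bigr).$$
Choose $p$ to be a large multiple of $a^{-2}$ and iterate. $\square$

**Proposition 4.2.** *Fix $\epsilon',b>0$. W.o.p., for all $t$ and $z\in\mathcal U_t^{2R}$,*
$$|G_t(x,w)|\le N^{-b}\qquad\text{whenever}\quad|x-w|\ge N^{\epsilon'}\ell_t.$$

*Proof.* Fix a site $x_0$ and an integer $n\ge3$. Let $\phi:=|\cdot-x_0|$ and $\mathcal DX:=[\phi,X]$. Consider
$$V:=y\|\mathcal D^nG\|_{\rm HS}^2=\sum_{x,w}P_{xw}(\phi_x-\phi_w)^{2n}.$$

We need an inequality of Gagliardo–Nirenberg type: for $0<j<n$,
$$\|\mathcal D^jG\|_{S_{2n/j}}\le C\log N\,\|G\|^{1-j/n}\|\mathcal D^nG\|_{\rm HS}^{j/n}.\tag{4.1}$$
To prove it, split $\mathcal D^jG$ into $O(\log N)$ pieces by a smooth dyadic partition of unity in the integer $\phi_x-\phi_w$. By Fourier inversion, the piece at scale $2^l$ is a superposition of the matrices $e^{is\phi}Ge^{-is\phi}$ with total weight at most $C2^{lj}$. Its operator norm is thus at most $C2^{lj}\|G\|$. Its Hilbert–Schmidt norm is at most $C2^{l(j-n)}\|\mathcal D^nG\|_{\rm HS}$. Interpolating between these two bounds gives (4.1).

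Since $\mathcal Du=0$, the Leibniz rule, Hölder's inequality for Schatten norms and (4.1) give
$$\|\mathcal D^n(GuG)\|_{\rm HS}\le C\log^2N\,\|u\|_\infty h^{-1}\|\mathcal D^nG\|_{\rm HS}.$$
So the terms containing $u$ contribute $o(1)V/y$ to the drift of $V$. The rest of the drift is
$$y^{-1}\Bigl(-\mu V+\sum_{x,v,w}P_{xv}P_{vw}(\alpha+\beta)^{2n}\Bigr),\qquad \alpha:=\phi_x-\phi_v,\quad \beta:=\phi_v-\phi_w.$$
Let $r_t:=N^{2a}\ell_t$, with $a\le\epsilon'/3$ small. If one of the two jumps is shorter than $r_t$, we use
$$(\alpha+\beta)^{2n}\le\tfrac54(\alpha^{2n}+\beta^{2n})+Cr_t^{2n}.$$
Otherwise we use the bound $4^n(\alpha^{2n}+\beta^{2n})$ together with Lemma 4.1. Altogether, the drift of $V$ is at most $y^{-1}(2\mu V+CNr_t^{2n})$. Hence the drift of $y^2V$ is at most $CNy\,r_t^{2n}$.

Stop at the first time $\tau'$ at which $\tau$ is reached or the bound of Lemma 4.1 fails. Since $r_t^{2n}$ is proportional to $h_t^{-n}$ and $n\ge3$, integration gives
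$$\mathbb E\bigl(V_t1_{\{t<\tau'\}}\bigr)\le C_nN^Cr_t^{2n},$$
with $C$ independent of $n$. Here $V_0$ was bounded by Lemma 3.2(1).

Keep only the row $x=x_0$ in $V$, apply Markov's inequality, and take $n$ large. This proves the claim for fixed $t$. It extends to all $t$ by a net, using the Hölder continuity of $B$. $\square$

### 4.2 Concentration of the drift

**Proposition 4.3.** *Let $S_t(z):=1_{\{\tau=\infty\}}\sum_xu_t(x)^2$. Uniformly in $t$ and $z\in\mathcal U_t^{2R}$,*
$$\operatorname{Var}(S_t)^{1/2}\prec\sqrt N\,\ell_t^{d/2}\lambda^{-2}h_t+\Psi\sqrt{\mathcal M_t}/h_t.$$

*Proof.* Fix $t$. Partition the torus into $O(\mathcal M_t)$ boxes $\mathcal B$ of side comparable to $\min\{\ell_t,L\}$, so that $|\mathcal B|\asymp N/\mathcal M_t$. Put $S^{\mathcal B}:=\sum_{x\in\mathcal B}u_x^2$.

*Cancellation within a box.* By (3.4),
$$d(S^{\mathcal B}/h^2)=h^{-2}\sum_{x\in\mathcal B}\bigl[(K^2)_{xx}+2\kappa u_x(Ku)_x\bigr]ds-2h^{-2}(K1_{\mathcal B}u)\cdot dB.$$
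For $s\le t$ we have $\ell_s\le\ell_t$. By Proposition 4.2, only the values of $u$ within $N^{\epsilon'}\ell_t$ of $\mathcal B$ matter in $1_{\mathcal B}Ku$. So (a) and (b) give
$$\|1_{\mathcal B}Ku\|_2+\|K1_{\mathcal B}u\|_2\prec\Psi|\mathcal B|^{1/2}\psi/h.$$
Together with (3.12), this bounds the drift by $O_\prec\bigl(|\mathcal B|(\lambda^{-2}+\Psi q)h^{-2}\bigr)$. The martingale is $O_\prec\bigl(\Psi(|\mathcal B|q_t)^{1/2}h_t^{-2}\bigr)$, and the initial value is $O(|\mathcal B|)$. Since $|\mathcal B|q_th_t^2\ge c$, we obtain
$$S_t^{\mathcal B}\prec|\mathcal B|h_t(\lambda^{-2}+\Psi q_t)\le C|\mathcal B|h_t\lambda^{-2}+C\Psi/h_t.\tag{4.2}$$

*Independence of distant boxes.* Let $r:=N^{\epsilon'}\ell_t$ and $n:=\lceil\log^2N\rceil$. Resample the Brownian motions at distance more than $(n+1)r$ from $\mathcal B$, and mark the new flow by a tilde. Both flows obey the above bounds w.o.p. The resolvent identity gives
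$$|G_{xx}-\tilde G_{xx}|\le\sum_w|G_{xw}||\tilde G_{xw}|\bigl(|B_w-\tilde B_w|+h|m_w-\tilde m_w|\bigr).\tag{4.3}$$
Let $\gamma_j(s)$ be the maximum of $|m_s-\tilde m_s|$ within distance $(n+1-j)r$ of $\mathcal B$. Then $\gamma_0\le1$. By (3.2), (3.8), (4.3) and Proposition 4.2, for any fixed $b$,
$$\gamma_j(s)\le N^{-b}+C\int_0^s\gamma_{j-1}(s')\,\frac{ds'}{h_{s'}}.$$
Iteration gives $\gamma_n\le N^{C-b}+(C\log N)^n/n!$. By (4.3) again, resampling changes $1_{\{\tau=\infty\}}S_t^{\mathcal B}$ by an amount that is negligible in $L^2$.

Up to negligible errors, we may therefore replace each box sum by its conditional expectation given the Brownian motions within $(n+1)r$ of the box. Each of the new variables is independent of all but $CN^{3\epsilon'}\log^6N$ of the others. As $\epsilon'$ is arbitrary, (4.2) gives the claim. $\square$

## 5. Gaussian limit law

We first extend (3.13) to two spectral parameters. Abbreviate $\tilde q:=q+\lambda^{-2}/\Psi$. By (3.1),
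$$\int_0^T\frac{N\tilde q_t}{h_t}\,dt\le C\mathfrak s^2\log N.\tag{5.1}$$

**Lemma 5.1.** *There is $\alpha\in(0,1)$ such that, simultaneously for $t\le T$ and $z,z'\in\mathcal U_t^R$, both*
$$\partial_z\partial_{z'}\operatorname{Tr}\bigl(K(z)K(z')\bigr)\qquad\text{and}\qquad\partial_z\partial_{\bar z'}\Bigl[\operatorname{Tr}\bigl(K(z)\overline{K(z')}\bigr)-2\operatorname{Tr}\Theta(z,z')^2\Bigr]$$
*are $O_\prec(\Psi^\alpha N\tilde q/h^2)$.*

*Proof.* The first claim follows from (3.12) and Cauchy's formula.

Let $F$ be the expression in square brackets. It is holomorphic in $(z,\bar z')$. For $z,z'\in\mathcal U_t^{4R}$ it is $O_\prec(N\tilde q)$ by (d), and on the diagonal $z=z'$ it is $O_\prec(\Psi N\tilde q)$ by (3.13).

In the coordinates $z=\zeta_1+i\zeta_2$ and $\bar z'=\zeta_1-i\zeta_2$, the diagonal is the set where $\zeta_1,\zeta_2$ are real. Apply the two-constants theorem first in $\zeta_1$ and then in $\zeta_2$. This gives $F\prec\Psi^{\alpha'}N\tilde q$, for some $\alpha'>0$, on a bidisc of radius $ch$ around a diagonal point. Applying it again in $z$ and in $\bar z'$ extends the bound, with a smaller exponent, to all $z,z'\in\mathcal U_t^{2R}$. After rescaling by $h$ the domains form a compact family, so the exponent is uniform. Cauchy's formula finishes the proof. $\square$

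*Proof of Theorem 1.5.* We may increase $R$. Consider the corrected log-determinant
$$\Phi_t(z):=\log\det(H_0+B(t)-Z_t)+\tfrac12(T-t)\sum_xm_t(x)^2.$$
Its Itô drift is
$$\sum_x\Bigl[-\tfrac12G_{xx}^2+G_{xx}m_x-\tfrac12m_x^2-(T-t)(G_{xx}-m_x)\dot m_x\Bigr].$$
By (3.2), this means that
$$d\Phi=\sum_xG_{xx}\,dB_x-\bigl(\kappa-\tfrac12\bigr)\sum_xu_x^2\,dt.$$
We may differentiate in $z$, because $\partial_z\Phi$ is a smooth function of $B$ and of the absolutely continuous processes $m$ and $\partial_zm$. Define
$$g_t(x):=\partial_zG_t(x,x),\qquad Y_t(z):=-\int_0^{t\wedge\tau}g\cdot dB.$$
Since $\partial_z\Phi_T=-\operatorname{Tr}(H-z)^{-1}$, on $\{\tau=\infty\}$ we have
$$\operatorname{Tr}(H-z)^{-1}=-\partial_z\Phi_0+Y_T(z)+\int_0^T\bigl(\kappa-\tfrac12\bigr)\partial_zS_t\,dt.$$
The first term on the right is deterministic. By Cauchy's formula, Proposition 4.3 and (3.1), the standard deviation of the last term is
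$$\prec\int_0^T\Bigl(\sqrt N\,\ell_t^{d/2}\lambda^{-2}+\Psi\frac{\sqrt{\mathcal M_t}}{h_t^2}\Bigr)dt\le C\sqrt N\lambda^{-d}+C\Psi\mathfrak s\le C\Psi\mathfrak s.$$
This proves (1.2).

We turn to the brackets. By (3.3),
$$dg=-\partial_zK\,dB+\kappa\,\partial_z(Ku)\,dt,$$
and $|g_0(x)|\le C$ by Lemma 3.2(1). Proposition 3.3 and Cauchy's formula give
$$\|\partial_zK\|\le C\Psi h^{-2},\qquad \sum_w|\partial_zK_{xw}|^2\prec qh^{-2},\qquad \|\partial_z(Ku)\|_2\prec\Psi\sqrt N\,\psi h^{-2}.$$
Lemma 3.1 then yields $\|g\|_2^2\prec Nq/h$.

Let $\#$ now denote evaluation at $z'$, with or without complex conjugation. Apply Itô's formula to $g\cdot g^\#$. The second-order term is $\operatorname{Tr}(\partial_zK\,(\partial_zK)^\#)$. The remaining drift is $O_\prec(\Psi Nq/h^2)$. The martingale is $O_\prec(\Psi\sqrt{Nq}/h^2)$, which is $O_\prec(\Psi Nq/h)$ because $Nqh^2\ge1$. Therefore
$$g_t\cdot g_t^\#=\int_0^t\operatorname{Tr}\bigl(\partial_zK\,(\partial_zK)^\#\bigr)ds+O_\prec(N+\Psi Nq_t/h_t).$$
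Integrate this over $t$ and use Lemma 5.1, (5.1) and (3.1). Up to errors $O_\prec(\Psi^\alpha\mathfrak s^2)$, the bracket $\langle Y(z),Y(z')\rangle_T$ vanishes, while $\langle Y(z),\overline{Y(z')}\rangle_T$ equals
$$2\int_0^T(T-s)\,\partial_z\partial_{\bar z'}\operatorname{Tr}\Theta_s^2\,ds=\sum_k\int_0^{2\mu T}\frac{12s\,ds}{\bigl(\mathsf D|k|^2-i(z-\bar z')+s\bigr)^4}.$$
Extending the integral to infinity and the sum to $(2\pi/L)\mathbb Z^d$ costs $O(N)=o(\mathfrak s^2)$, and the result is $\mathcal C(z,z')$. This proves (1.3). $\square$

The theorems concern arbitrary sequences of parameters, so their conclusions are uniform over the range in Assumption 1.1. Below we use this with a slightly larger $I$ and a smaller $\delta$.

*Proof of Theorem 1.2.* Write $\mathcal M:=\mathcal M_T$ and $\theta:=E_{\rm Th}/\eta$. Since $\vartheta(s)\asymp1+s^{-d/2}$, we have $\sigma_f^2\asymp\mathcal M$.

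Let $\tilde f$ be a compactly supported almost analytic extension of $f$ that commutes with conjugation and satisfies $|\bar\partial\tilde f|\le C_j|\operatorname{Im}\zeta|^j$ for all $j$. The Helffer–Sjöstrand formula reads
$$\mathcal N(f)=\frac2\pi\operatorname{Re}\int_{\operatorname{Im}\zeta>0}\bar\partial\tilde f(\zeta)\,\eta\operatorname{Tr}(H-E-\eta\zeta)^{-1}\,d^2\zeta.$$
Fix $b\in(0,1)$ and split the integral into three regions.

The region $\operatorname{Im}\zeta\le N^{-\delta/2}$ is negligible, by the trivial bound on the resolvent.

For $N^{-\delta/2}\le\operatorname{Im}\zeta\le b$, apply Theorem 1.5 at the energy $E+\eta\operatorname{Re}\zeta$ and the scale $\eta\operatorname{Im}\zeta$. It bounds the variance of $\eta\operatorname{Tr}(H-E-\eta\zeta)^{-1}$ by $C\mathcal M/(\operatorname{Im}\zeta)^2$. So this region contributes a standard deviation of at most $Cb\sqrt{\mathcal M}$.

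For $\operatorname{Im}\zeta\ge b$, use (1.2) to replace the centered trace by $Y_T$. By the stochastic Fubini theorem, the result is the terminal value of a real continuous martingale. Note that
$$\eta^2\mathcal C(E+\eta\zeta,E+\eta\zeta')=2\int_0^\infty s\,e^{is(\zeta-\bar\zeta')}\vartheta(\theta s)\,ds.$$
By (1.3), the bracket of this martingale is $\sigma_{f,b}^2+o(\mathcal M)$ in $L^1$, where
$$\sigma_{f,b}^2:=\frac4{\pi^2}\int_0^\infty\Bigl|\int_{\operatorname{Im}\zeta\ge b}\bar\partial\tilde f(\zeta)e^{is\zeta}\,d^2\zeta\Bigr|^2s\,\vartheta(\theta s)\,ds.$$
For $b=0$ the inner integral equals $\hat f(s)/(2i)$ by Stokes' theorem, so $\sigma_{f,0}=\sigma_f$. Minkowski's inequality gives $|\sigma_{f,b}-\sigma_f|\le Cb\sqrt{\mathcal M}$.

A continuous martingale whose terminal bracket converges in probability to a constant is asymptotically normal. Both claims follow by letting $L\to\infty$ and then $b\downarrow0$. $\square$

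*Proof of Theorem 1.3.* By the Cramér–Wold device, it suffices to treat $\mathcal N(f)$ for a step function
$$f=\sum_lc_l1_{(-\infty,x_l]},\qquad \sum_lc_l=0.$$
Let $f_j$ be the convolution of $f$ with a smooth compactly supported mollifier at scale $2^{-j}$. There is a fixed $\Omega\in C_c^\infty$ such that
$$f_{j+1}-f_j=\sum_lc_l\,\Omega\bigl(2^j(\cdot-x_l)\bigr).$$
Let $j_1$ be the largest $j$ with $2^{-j}\eta\ge N^{-1+\delta/4}$. For $j\le j_1$, Theorem 1.2 at the scale $2^{-j}\eta$ gives
$$\operatorname{Var}\bigl(\mathcal N(f_{j+1}-f_j)\bigr)^{1/2}\le C\bigl(1+2^{-jd/4}\theta^{-d/4}\bigr).$$
The function $f-f_{j_1}$ is bounded, and it only sees boundedly many energy intervals of length $O(N^{-1+\delta/4})$. By (3.8) at time $T$ and at this scale, these intervals contain $O(N^{\delta/4})$ eigenvalues w.o.p. Since $\theta^{-d/4}\ge N^{\delta/2}$ and $j_1\le C\log N$, we get for each fixed $j$
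$$\limsup_{L\to\infty}\ \theta^{d/4}\operatorname{Var}\bigl(\mathcal N(f-f_j)\bigr)^{1/2}\le C2^{-jd/4}.$$

By Poisson summation, $\theta^{d/2}\vartheta(\theta s)\to(4\pi s)^{-d/2}$, and the left side is at most $C(1+s^{-d/2})$. Apply Theorem 1.2 to $f_j$ and then let $j\to\infty$. It follows that $\theta^{d/4}(\mathcal N(f)-\mathbb E\mathcal N(f))$ converges, together with its second moment, to a centered normal of variance
$$\frac1{\pi^2(4\pi)^{d/2}}\int_0^\infty s^{1-d/2}|\hat f(s)|^2\,ds.$$
For the indicator of an interval of length $x$ we have $|\hat f(s)|^2=2(1-\cos xs)/s^2$. The integral then equals $\pi x$ in $d=2$ and $\frac43\sqrt{2\pi}\,x^{3/2}$ in $d=3$. This gives the stated constants $C_d$. $\square$
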